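\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{Lipschitz regularity for widely degenerate parabolic equations with arbitrary anisotropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study local weak solutions of
\[
\partial_t u-\dv \nabla F(Du)=f\qquad\text{in }\Omega_T=\Omega\times(0,T),
\]
where $F$ is a coercive, doubling, convex function on $\R^n$. Suppose that $F^{1/p}$ is convex at infinity for some $p>1$, and that $f\in L^r_{loc}$ with $r>n+2$ ($r>n$ in the stationary case). We prove that every locally bounded solution has a locally bounded spatial gradient. The integrand need not be differentiable, strictly convex or of splitting type. Its degeneracy set may be unbounded, and its growth rates in different directions may be arbitrarily far apart. If $F$ is merely convex and satisfies a lower doubling condition, and $f$ is bounded, we show that the gradient is locally integrable to every finite power. As an application, we obtain the Sobolev regularity of nonlinear functions of the gradient and the existence of the weak time derivative, with no restriction on the anisotropy.
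\end{abstract}

\section{Introduction}

This paper concerns the interior regularity of scalar solutions $u:\Omega_T\to\R$ of
\begin{equation}\label{eq}
\partial_t u-\dv\nabla F(Du)=f\qquad\text{in }\Omega_T=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, and $F:\R^n\to[0,\infty)$ is convex. If $F$ is not differentiable, $\nabla F(Du)$ stands for a selection of the subdifferential (see Definition \ref{def}).

Two integrands motivate our study:
\begin{align}
F(\xi)&=\frac1p(|\xi|-\lambda)_+^p,\label{iso}\\
F(\xi)&=\sum_{i=1}^n\frac1{p_i}(|\xi_i|-\lambda_i)_+^{p_i},\label{aniso}
\end{align}
with $\lambda,\lambda_i\ge0$. The first appears in filtration with a threshold pressure gradient and in congested traffic. The second appears when the traffic runs along a grid \cite{BC}.

For \eqref{iso} the theory is well developed. Ambrosio \cite{A} proved that a nonlinear function of $Du$ is weakly differentiable under a Besov assumption on $f$. The gradient is locally bounded \cite{AB,Br}, and it is continuous away from the degeneracy set (see \cite{St} and the references there). These results use the fact that the operator behaves like the $p$-Laplacian once $|Du|$ is large. This fails for \eqref{aniso}: the Hessian degenerates on an unbounded set, and the growth depends on the direction. In such cases the basic question, on which higher regularity depends, is whether $Du$ is bounded at all. We answer it for a class of integrands that is defined without any reference to a model operator.

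Let us first recall what is known. Giaquinta \cite{G} and Marcellini \cite{M} showed that stationary solutions can be unbounded when the anisotropy is large, so the question has to be asked for bounded solutions. The available gradient bounds are of three main kinds.

The first kind requires uniform convexity or uniform ellipticity at infinity \cite{CE,FFM,MM}. The second allows the Hessian to lie between $|\xi|^{p-2}$ and $|\xi|^{q-2}$, but needs $q$ close to $p$ \cite{BDM,M}. For bounded minimizers, typical restrictions are $q<p+1$ or $q<p+2$ \cite{CKP,Ch}.

The third kind, which is the closest to our work, exploits the splitting structure of \eqref{aniso}. Bousquet, Brasco, Leone and Verde \cite{BBLV1} treated the elliptic problem with equal exponents $p_i=p\ge2$. For $\lambda_i=0$, bounded minimizers were shown to be Lipschitz by Bousquet and Brasco \cite{BB} when all $p_i\ge2$, and by Bousquet, Brasco and Leone \cite{BBL} when all $p_i\le2$. Orthotropic integrands with Orlicz growth are considered in \cite{LOS}. In the parabolic setting, a gradient bound for $\lambda_i=0$ and equal exponents $p\ge2$ is proved in \cite{BBLV2}. For widely degenerate diffusion with different exponents, the recent paper \cite{ACC} establishes local boundedness and semicontinuity of solutions.

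We make two assumptions. The first is that $F$ is coercive and doubling: for some $L\ge1$,
\begin{equation}\label{F1}\tag{F1}
\lim_{|\xi|\to\infty}F(\xi)=\infty,\qquad F(\pm2\xi)\le L\,(1+F(\xi))\quad\text{for all }\xi\in\R^n.
\end{equation}
The second is that some root of $F$ is convex at infinity:
\begin{equation}\label{F2}\tag{F2}
\max\{F,\ell_*\}^{1/p}\ \text{ is convex for some }p>1\text{ and some }\ell_*\ge0.
\end{equation}
Our main result is the following. The notation is explained in Section \ref{sec:prelim}.

\begin{thm}\label{thm1}
Let $F$ satisfy \eqref{F1} and \eqref{F2}, and let $f\in L^r_{loc}(\Omega_T)$ with $r>n+2$. If $u\in L^\infty_{loc}(\Omega_T)$ is a local weak solution of \eqref{eq}, then
\[
Du\in L^\infty_{loc}(\Omega_T,\R^n).
\]
Furthermore, for every cylinder $Q_R(z_0)\Subset\Omega_T$ with $R\le1$,
\begin{equation}\label{main}
\|Du\|_{L^\infty(Q_{R/2}(z_0))}\le C\left(\frac{1+\|u\|_{L^\infty(Q_R(z_0))}+\|f\|_{L^r(Q_R(z_0))}}{R}\right)^{\kappa},
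\end{equation}
where $C$ and $\kappa$ depend only on $n$, $r$ and $F$. For stationary solutions, the same conclusions hold for every $r>n$.
\end{thm}

\begin{rem}\label{rem:ex}
Theorem \ref{thm1} applies to every coercive finite sum
\[
F=\sum_j G_j^{\,p_j},\qquad p_j>1,
\]
of powers of non-negative convex doubling functions $G_j$. Indeed, for $p=\min_jp_j$, the root $F^{1/p}$ is the $\ell^p$-norm of the convex functions $G_j^{p_j/p}$. This covers:
\begin{itemize}
\item \eqref{iso}, and \eqref{aniso} with arbitrary $p_i>1$ and $\lambda_i\ge0$;
\item non-splitting integrands $\sum_j|A_j\xi|^{p_j}$, where the matrices $A_j$ have no common kernel;
\item $\|\xi\|^p$ for any norm, and $\mathrm{dist}(\xi,\mathcal K)^p$ for any compact convex set $\mathcal K$.
\end{itemize}
As far as we know, the parabolic result is new already for \eqref{aniso} with $\lambda_i=0$ and unrestricted exponents.
\end{rem}

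\begin{rem}
The boundedness of $u$ cannot be dropped, since the examples in \cite{G,M} satisfy \eqref{F1} and \eqref{F2}. Thus, for this class of equations, unboundedness is the only obstruction to Lipschitz regularity in space. One cannot take $p=1$: every increasing function of $x_1$ of class $W^{1,1}$ is a solution for $F(\xi)=|\xi|$ and $f=0$. Finally, the theorem fails for the heat equation when $r=n+2$, and for the Poisson equation when $r=n$.
\end{rem}

We now describe the proof. For smooth $F$, condition \eqref{F2} says that
\[
\langle\nabla^2F(\xi)\zeta,\zeta\rangle\ge\frac{\langle\nabla F(\xi),\zeta\rangle^2}{p'\,F(\xi)}\qquad\text{for large }|\xi|.
\]
This gives ellipticity in a single direction, and no upper bound on the Hessian. The usual combination of a Caccioppoli inequality with the Sobolev inequality is therefore unavailable. We estimate only the \emph{divergence} of the truncated flux
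\[
V=\phi(F(Du))\,\nabla F(Du),
\]
for which one direction is enough. We then replace the Sobolev inequality by an integration by parts of $V$ against $D(u-w)$. Here $w$ is an average of $u$, taken at a scale determined by the measure of a superlevel set of $F(Du)$. This closes a De Giorgi iteration.

Two ingredients have well-known precedents. The positivity of $\tr\big((D[\nabla F(Du)])^2\big)$ underlies the estimates for the flux in \cite{CM,GM}. Integration by parts against a bounded solution is used in \cite{BB,CKP,Ch}.

It is natural to ask what remains when no ellipticity at all is assumed. We replace \eqref{F2} by the weaker lower doubling condition
\begin{equation}\label{F3}\tag{F3}
F(s\xi)\le L\,(1+s^pF(\xi))\qquad\text{for all }s\in[0,1],\ \xi\in\R^n,
\end{equation}
with some $p>1$. This concerns only the size of $F$, and it allows $F$ to be piecewise affine.

\begin{thm}\label{thm2}
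Let $F$ be a convex function satisfying \eqref{F1} and \eqref{F3}, and let $f\in L^\infty_{loc}(\Omega_T)$. If $u\in L^\infty_{loc}(\Omega_T)$ is a local weak solution of \eqref{eq}, then
\[
Du\in L^s_{loc}(\Omega_T,\R^n)\qquad\text{for every }s<\infty.
\]
\end{thm}

\begin{rem}
Let $F\ge0$ be any convex function with $L^{-1}|\xi|^p-L\le F(\xi)\le L(1+|\xi|)^p$. Local minimizers of $\int F(Du)\,dx$ are locally bounded and H\"older continuous for some small exponent \cite{GG}. Theorem \ref{thm2} shows that they are in fact H\"older continuous for \emph{every} exponent less than $1$.
\end{rem}

The proof of Theorem \ref{thm2} is independent of that of Theorem \ref{thm1}. It compares $u$ with a supremum of its own translates, in the spirit of the classical translation method and of the doubling of variables in \cite{IL}. The comparison is made in integral form, so that only the monotonicity and the growth of $\nabla F$ are used.

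Once the gradient is bounded, the anisotropy no longer obstructs second-order estimates of the type studied in \cite{A}.

\begin{thm}\label{thm3}
Under the assumptions of Theorem \ref{thm1}, suppose in addition that $F\in C^{1,1}_{loc}(\R^n)$ and $Df\in L^1_{loc}(\Omega_T,\R^n)$. Let $\mathcal V:\R^n\to\R^m$ be such that, for every $\rho>0$,
\begin{equation}\label{Vcond}
|\mathcal V(\xi)-\mathcal V(\zeta)|^2\le C_\rho\,\langle\nabla F(\xi)-\nabla F(\zeta),\xi-\zeta\rangle\qquad\text{for }|\xi|,|\zeta|\le\rho.
\end{equation}
Then
\[
\mathcal V(Du)\in L^2_{loc}\big(0,T;W^{1,2}_{loc}(\Omega,\R^m)\big).
\]
The choice $\mathcal V=\nabla F$ is always admissible, and $\partial_tu\in L^2_{loc}(\Omega_T)$.
\end{thm}

For \eqref{aniso} with arbitrary $p_i\ge2$, one may take $\mathcal V_i(\xi)=(|\xi_i|-\lambda_i)_+^{p_i/2}\,\mathrm{sign}\,\xi_i$. In the isotropic case \eqref{iso}, the result of \cite{A} requires less differentiability of $f$.

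We do not know whether the gradient is bounded under the assumptions of Theorem \ref{thm2}. We also note that an integrand with Hessian between $|\xi|^{p-2}$ and $|\xi|^{q-2}$ need not satisfy \eqref{F1} or \eqref{F2}, so our results do not cover that whole class.

\subsection{Plan of the paper}

Section \ref{sec:prelim} contains the notation, some inequalities for convex functions and two iteration lemmas. In Section \ref{sec:reg} we approximate a given solution by smooth ones and prove estimates that do not depend on the approximation (Propositions \ref{prop:lip} and \ref{prop:int}). Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec:proofs}, and Theorem \ref{thm3} in Section \ref{sec:time}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and essential definitions}

We write $z=(x,t)$ and
\[
Q_\rho(z_0)=B_\rho(x_0)\times(t_0-\rho^2,t_0),
\]
and we omit the vertex when it is fixed. The symbol $D$ denotes derivatives in $x$, and $\nabla$ derivatives in the gradient variable $\xi$. The subdifferential and the convex conjugate of $F$ are $\partial F$ and $F^*$, and $p'=p/(p-1)$. The letter $C$ denotes constants that may change from line to line.

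\begin{defn}\label{def}
A function $u\in L^1_{loc}(\Omega_T)$ with $|Du|,F(Du)\in L^1_{loc}(\Omega_T)$ is a \emph{local weak solution} of \eqref{eq} if there is a field $\sigma\in L^1_{loc}(\Omega_T,\R^n)$ such that $\sigma\in\partial F(Du)$ almost everywhere and
\[
\int_{\Omega_T}\big(u\,\partial_t\varphi-\langle\sigma,D\varphi\rangle\big)\,dz=-\int_{\Omega_T}f\varphi\,dz\qquad\text{for all }\varphi\in C_0^\infty(\Omega_T).
\]
The solution is \emph{stationary} if $u$, $\sigma$ and $f$ do not depend on $t$.
\end{defn}

Under \eqref{F1}, local minimizers of $\int F(Du)\,dx$ are stationary solutions with $f=0$. Indeed, $\Psi\mapsto\int F(Du+\Psi)\,dx$ is then locally a continuous convex functional on $L^q$ for large $q$, and the chain rule for subdifferentials applies.

\subsection{Algebraic inequalities}

Conditions \eqref{F2} and \eqref{F3} remain true if $p$ is decreased. We therefore assume from now on that $1<p\le2$.

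Given $q\ge2$ and $K\ge1$, we say that a convex function $F\ge0$ belongs to the class $\mathcal C(p,q,K)$ if, for all $\xi\in\R^n$ and $s\in[0,1]$,
\begin{gather}
|\xi|^p\le K(1+F(\xi)),\qquad F(\xi)\le K(1+|\xi|)^q,\label{growth}\\
F(2\xi)\le K(1+F(\xi)),\qquad F(s\xi)\le K(1+s^pF(\xi)).\label{doubling}
\end{gather}
We always put $\theta=1/q\in(0,\frac12]$.

\begin{lem}\label{lem:class}
Condition \eqref{F2} implies \eqref{F3}, with a possibly larger $L$. If $F$ satisfies \eqref{F1} and \eqref{F3}, then $F\in\mathcal C(p,q,K)$ for some $q$ and $K$.
\end{lem}

\begin{proof}
If $G=\max\{F,\ell_*\}^{1/p}$ is convex, then $F(s\xi)\le(G(0)+sG(\xi))^p$, which gives \eqref{F3}.

Iterating \eqref{F1} gives the upper bound in \eqref{growth} with $q=\max\{2,\log_2(1+L)\}$. Next, choose $R_0$ with $F\ge2L$ on $\partial B_{R_0}$. For $|\xi|\ge R_0$, condition \eqref{F3} with $s=R_0/|\xi|$ yields $F(\xi)\ge(|\xi|/R_0)^p$.
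\end{proof}

\begin{lem}\label{lem:alg}
Let $F\in\mathcal C(p,q,K)$. There are constants $C$ and $b\ge1$, depending only on $p,q,K$, with the following properties.
\begin{itemize}
\item[(i)] If $\sigma\in\partial F(\xi)$, then $|\sigma|\le C(1+F(\xi))^{1-\theta}$.
\item[(ii)] If $F\in C^1$ and $F(\xi)\ge b\,(1+F(\zeta))$, then
\[
\langle\nabla F(\xi)-\nabla F(\zeta),\xi-\zeta\rangle\ge\tfrac12F(\xi).
\]
\end{itemize}
\end{lem}

\begin{proof}
For every $\zeta$ we have
\[
\langle\sigma,\zeta\rangle\le F(\xi+\zeta)\le F(2\xi)+F(2\zeta)\le C(1+F(\xi)+|\zeta|^q).
\]
Taking $\zeta$ parallel to $\sigma$ with $|\zeta|^q=1+F(\xi)$ gives (i).

For (ii), convexity gives $\langle\nabla F(\xi),\xi-\zeta\rangle\ge F(\xi)-F(\zeta)$. Moreover, for $0<s\le\frac12$,
\begin{align*}
s\,\langle\nabla F(\zeta),\xi-\zeta\rangle&\le F(s\xi+(1-s)\zeta)\le F(2s\xi)+F(2(1-s)\zeta)\\
&\le K(2s)^pF(\xi)+C(1+F(\zeta)).
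\end{align*}
Choose $s$ so that $2^pKs^{p-1}\le\frac14$. Then
\[
\langle\nabla F(\xi)-\nabla F(\zeta),\xi-\zeta\rangle\ge\tfrac34F(\xi)-C(1+F(\zeta)),
\]
and (ii) follows.
\end{proof}

\subsection{Iteration lemmas}

The following facts can be found in \cite[Lemmas 7.1 and 6.1]{Gi}.

\begin{lem}\label{lem:it1}
Let $A,\beta>0$ and $B>1$. If $y_j\ge0$, $y_{j+1}\le AB^jy_j^{1+\beta}$ and $y_0\le A^{-1/\beta}B^{-1/\beta^2}$, then $y_j\to0$.
\end{lem}

\begin{lem}\label{lem:it2}
Let $Z\ge0$ be bounded on $[R/2,R]$. If
\[
Z(\rho)\le\tfrac12Z(\rho')+A(\rho'-\rho)^{-\kappa}\qquad\text{for }R/2\le\rho<\rho'\le R,
\]
then $Z(R/2)\le C(\kappa)AR^{-\kappa}$.
\end{lem}

\section{The regularization}\label{sec:reg}

In this section $F$ satisfies \eqref{F1} and \eqref{F3}. Let $\varrho_\eps$ be a standard even mollifier. For $\eps\in(0,1]$ we set
\[
F^\eps(\xi)=\min_{\zeta\in\R^n}\Big\{F(\zeta)+\frac{|\xi-\zeta|^2}{2\eps}\Big\},\qquad
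F_\eps(\xi)=(F^\eps*\varrho_\eps)(\xi)+\eps|\xi|^2.
\]

\begin{lem}\label{lem:Feps}
The function $F_\eps$ is smooth and $2\eps I\le\nabla^2F_\eps\le(2\eps+\eps^{-1})I$. As $\eps\to0$, we have $F_\eps\to F$ and $F_\eps^*\to F^*$ locally uniformly. There is $K$, independent of $\eps$, such that $F_\eps\in\mathcal C(p,q,K)$. If \eqref{F2} holds, then $K$ can be chosen so that also
\begin{equation}\label{rankone}
\langle\nabla F_\eps(\xi),\zeta\rangle^2\le p'F_\eps(\xi)\,\langle\nabla^2F_\eps(\xi)\zeta,\zeta\rangle\qquad\text{whenever }F_\eps(\xi)\ge K,\ \zeta\in\R^n.
\end{equation}
\end{lem}

\begin{proof}
The Hessian bounds and the convergence $F_\eps\to F$ are standard properties of the Moreau envelope $F^\eps$.

Let $\zeta$ be the minimum point in the definition of $F^\eps(\xi)$. Using $2\zeta$ and $s\zeta$ as competitors, and recalling that $s^2\le s^p$, we see that $F^\eps$ satisfies \eqref{doubling} uniformly in $\eps$. Moreover, $F^\eps\le F$ and
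\[
|\xi|^p\le2|\zeta|^p+2(1+|\xi-\zeta|^2)\le C(1+F^\eps(\xi)).
\]
Thus $F^\eps$ satisfies \eqref{growth} uniformly as well. By convexity,
\[
F^\eps(\xi)\le(F^\eps*\varrho_\eps)(\xi)\le F^\eps(2\xi)+\max_{\overline B_2}F\le C(1+F^\eps(\xi)).
\]
Hence $1+F_\eps$ is uniformly comparable with $1+F^\eps+\eps|\xi|^2$, and so $F_\eps\in\mathcal C(p,q,K)$. By \eqref{growth}, for bounded $\sigma$ the supremum defining $F_\eps^*(\sigma)$ is attained in a fixed ball. This gives $F_\eps^*\to F^*$.

Now assume \eqref{F2}, and apply the same construction to $\tilde F=\max\{F,\ell_*\}$. Consider the class of non-negative functions whose $p$-th root is convex. It contains $|\cdot|^2$, because $p\le2$. By Minkowski's inequality, it is closed under sums and under convolution with $\varrho_\eps$. It is also closed under minimization in one of the variables. Therefore $\tilde F_\eps^{1/p}$ is convex. Differentiating twice gives the inequality in \eqref{rankone} for $\tilde F_\eps$.

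It remains to compare $F_\eps$ with $\tilde F_\eps$. If the minimum point $\zeta$ for $F^\eps(\xi)$ satisfies $F(\zeta)\ge\ell_*$, then $F^\eps(\xi)=\tilde F^\eps(\xi)$. Otherwise $\xi\in\zeta+\eps\,\partial F(\zeta)$ lies in a bounded set independent of $\eps$. Hence $F_\eps=\tilde F_\eps$ outside a fixed ball. After enlarging $K$, the condition $F_\eps(\xi)\ge K$ forces $\xi$ to lie outside that ball.
\end{proof}

Next we approximate the solution. The convergence proof uses the duality gap, as in the Brezis--Ekeland principle \cite{BE}. It requires no strict convexity.

\begin{prop}[Comparison estimate]\label{prop:approx}
Let $u$ be a local weak solution of \eqref{eq}, and let $Q=B\times I\Subset Q_R(z_0)\Subset\Omega_T$ with $R\le1$. Suppose that $M:=\|u\|_{L^\infty(Q_R(z_0))}<\infty$ and $f\in L^r(Q_R(z_0))$, where $2\le r\le\infty$. Then there are $\eps_j\to0$ and $v_j,g_j\in C^\infty(Q)$ such that
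\[
\partial_tv_j-\dv\nabla F_{\eps_j}(Dv_j)=g_j\quad\text{in }Q,\qquad v_j\to u\quad\text{in }L^2(Q),
\]
and
\[
|v_j|\le M+1,\qquad\|g_j\|_{L^r(Q)}\le2\|f\|_{L^r(Q_R(z_0))}+C(n)(M+1).
\]
If $u$ is stationary, then $v_j$ and $g_j$ can be taken independent of $t$.
\end{prop}

\begin{proof}
A subscript $\delta$ will denote mollification in $(x,t)$. For small $\delta$ we have $\partial_tu_\delta-\dv\sigma_\delta=f_\delta$ and $|u_\delta|\le M$ in $Q$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $[-M,M]$ and $\chi(s)=\mathrm{sign}\,s$ for $|s|\ge M+1$. We solve
\[
\begin{cases}
\partial_tv-\dv\nabla F_\eps(Dv)=g:=f_\delta-|f|_\delta\,\chi(v)-(v-u_\delta)&\text{in }Q,\\
v=u_\delta&\text{on the parabolic boundary of }Q.
\end{cases}
\]
In the stationary case we solve the corresponding Dirichlet problem in $B$.

A solution $v\in u_\delta+L^2(I;W_0^{1,2}(B))$ exists by the theory of monotone operators \cite[Chapter 2]{Li}. We have $\pm g\le0$ where $\pm v>M+1$, so testing with $(\pm v-M-1)_+$ shows that $|v|\le M+1$. Consequently $|g|\le2|f|_\delta+2M+1$. The equation is uniformly parabolic with smooth data, so $v$ is smooth in $Q$ by the classical interior theory \cite{LSU}.

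We test the difference of the equations for $v$ and $u_\delta$ with $v-u_\delta$. Since $\chi(v)(v-u_\delta)\ge0$, we obtain
\[
\int_Q|v-u_\delta|^2\,dz+\int_Q\langle\nabla F_\eps(Dv)-\sigma_\delta,Dv-Du_\delta\rangle\,dz\le0.
\]
By convexity and Young's inequality,
\[
\langle\nabla F_\eps(Dv),Dv-Du_\delta\rangle\ge F_\eps(Dv)-F_\eps(Du_\delta),\qquad
\langle\sigma_\delta,Dv\rangle\le F_\eps(Dv)+F^*_\eps(\sigma_\delta).
\]
Therefore
\[
\int_Q|v-u_\delta|^2\,dz\le\int_Q\big[F_\eps(Du_\delta)+F_\eps^*(\sigma_\delta)-\langle\sigma_\delta,Du_\delta\rangle\big]\,dz.
\]
For fixed $\delta$, as $\eps\to0$, the right-hand side tends to the integral of
\[
J_\delta:=F(Du_\delta)+F^*(\sigma_\delta)-\langle\sigma_\delta,Du_\delta\rangle.
\]
Since $\sigma\in\partial F(Du)$, we have $J_\delta\to0$ almost everywhere as $\delta\to0$. By the inequalities of Young and Jensen,
\[
0\le J_\delta\le\big[F(Du)+F(-Du)+2F^*(\sigma)\big]_\delta.
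\]
The function in brackets is locally integrable, by \eqref{F1} and because $-F(0)\le F^*(\sigma)\le F(2Du)$. Its mollifications thus converge in $L^1(Q)$, and so $J_\delta\to0$ in $L^1(Q)$. It now suffices to choose $\delta_j\to0$, and then $\eps_j$ small enough.
\end{proof}

\subsection{Uniform a priori estimates}

Throughout this subsection $F$ stands for one of the functions $F_\eps$. We assume that $R\le1$ and that $v,g\in C^\infty(\overline{Q_R})$ satisfy
\[
\partial_tv-\dv\nabla F(Dv)=g\qquad\text{in }Q_R.
\]
We abbreviate
\[
E=F(Dv),\qquad\sigma=\nabla F(Dv),\qquad A=\nabla^2F(Dv),
\]
so that
\begin{equation}\label{chain}
DE=D^2v\,\sigma,\qquad D_j\sigma_i=(A\,D^2v)_{ij}.
\end{equation}
All constants are independent of $\eps$.

\begin{prop}[Estimate for the truncated flux]\label{prop:cacc}
Assume \eqref{rankone}. Let $\phi$ be a non-decreasing, Lipschitz, piecewise affine function that vanishes on $(-\infty,K]$, and let $\Phi(s)=\int_0^s\phi$. Set
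\[
V=\phi(E)\,\sigma,\qquad\mathcal D=\sum_{i,j}D_iV_j\,D_j\sigma_i,\qquad\psi=n\phi(E)+p'E\phi'(E),
\]
with $\phi'=0$ at the corners of $\phi$. Then, almost everywhere,
\begin{equation}\label{key}
\mathcal D\ge0,\qquad(\dv V)^2\le\psi\,\mathcal D.
\end{equation}
Moreover, let $\rho\le R$ and let $\eta$ be smooth, with $0\le\eta\le1$ and $\eta=0$ near the parabolic boundary of $Q_\rho$. Then
\begin{multline}\label{cacc}
\sup_t\int_{B_\rho}\eta^2\Phi(E)\,dx+\int_{Q_\rho}\eta^2\mathcal D\,dz\\
\le C(n)\int_{Q_\rho}\Big[\Phi(E)|\partial_t\eta|+\psi\,\Big(|\sigma|^2\big(|D\eta|^2+|D^2\eta|\big)+g^2\Big)\Big]dz.
\end{multline}
\end{prop}

\begin{proof}
By \eqref{chain} we have $\sum_j\sigma_jD_j\sigma=A\,DE$. Hence
\[
\mathcal D=\phi(E)\tr\big((A\,D^2v)^2\big)+\phi'(E)\langle A\,DE,DE\rangle.
\]
The matrix $A\,D^2v$ is similar to the symmetric matrix $A^{1/2}D^2v\,A^{1/2}$, and its trace is $\dv\sigma$. Thus $(\dv\sigma)^2\le n\tr((A\,D^2v)^2)$. Combining this with \eqref{rankone} for $\zeta=DE$, we find
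\[
\mathcal D\ge\frac{\phi(E)}n(\dv\sigma)^2+\frac{\phi'(E)}{p'E}\langle\sigma,DE\rangle^2.
\]
Since $\dv V=\phi(E)\dv\sigma+\phi'(E)\langle\sigma,DE\rangle$, the Cauchy--Schwarz inequality gives \eqref{key}.

By the equation,
\[
\partial_t\Phi(E)=\langle V,D\partial_tv\rangle=\langle V,D(\dv\sigma)\rangle+\langle V,Dg\rangle.
\]
We multiply by $\eta^2$ and integrate over $B_\rho$. In the first term on the right, we integrate by parts first in $x_i$ and then in $x_j$. With summation over repeated indices,
\begin{align*}
\int\eta^2V_jD_iD_j\sigma_i\,dx&=-\int\eta^2\mathcal D\,dx-\int D_i(\eta^2)\,V_jD_j\sigma_i\,dx\\
&=-\int\eta^2\mathcal D\,dx+\int\big[\langle D^2(\eta^2)V,\sigma\rangle+\langle\sigma,D(\eta^2)\rangle\dv V\big]dx.
\end{align*}
The second integration by parts removes the derivatives of $\sigma$ that we cannot control, and leaves only $\dv V$. We also have
\[
\int\eta^2\langle V,Dg\rangle\,dx=-\int g\,\big(\eta^2\dv V+\langle V,D(\eta^2)\rangle\big)\,dx.
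\]
By \eqref{key}, the terms containing $\dv V$ are bounded pointwise by
\[
\eta\,|\dv V|\,\big(2|\sigma||D\eta|+|g|\big)\le\tfrac12\eta^2\mathcal D+\tfrac12\psi\,\big(2|\sigma||D\eta|+|g|\big)^2.
\]
For the remaining terms we use $|V|\le\psi|\sigma|$. Absorbing $\frac12\eta^2\mathcal D$ and integrating in time, we obtain \eqref{cacc}.
\end{proof}

We can now prove the central estimate of the paper.

\begin{prop}[Uniform gradient bound]\label{prop:lip}
Assume \eqref{rankone}. Let $r<\infty$, with $r>n+2$, or with $r>n$ if $v$ is independent of $t$. Put
\[
H=1+\|v\|_{L^\infty(Q_R)}+\|g\|_{L^r(Q_R)}.
\]
Then
\[
\sup_{Q_{R/2}}F(Dv)\le C\,(H/R)^\kappa,
\]
where $C$ and $\kappa$ depend only on $n,p,q,K$ and $r$.
\end{prop}

\begin{proof}
Fix $R/2\le\rho<\rho'\le R$, and set
\[
d=\rho'-\rho,\qquad\Lambda=\sup_{Q_{\rho'}}E.
\]
We shall show that $E\le\Lambda/2$ in $Q_\rho$, unless $\Lambda\le C(H/d)^\kappa$. We may therefore assume $\Lambda\ge4K$. By \eqref{growth} and Lemma \ref{lem:alg},
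\begin{equation}\label{sizes}
|Dv|\le C\Lambda^{1/p},\qquad|\sigma|\le C\Lambda^{1-\theta}\qquad\text{in }Q_{\rho'}.
\end{equation}
For $k\ge0$ define
\[
\ell_k=\tfrac\Lambda2\big(1-2^{-k-1}\big),\qquad\rho_k=\rho+2^{-k}d,\qquad Q^k=B^k\times I^k=Q_{\rho_k}.
\]
Thus $\ell_k\ge\Lambda/4\ge K$ and $\ell_{k+1}-\ell_k=2^{-k-3}\Lambda$. We also set
\begin{gather*}
S_k=Q^k\cap\{E>\ell_k\},\qquad Y_k=|S_k|,\qquad W_k=\Lambda^{2-2\theta}Y_k+\int_{S_k}g^2\,dz,\\
a_k=\sup_{t\in I^{k+1}}\big|\{x\in B^{k+1}:E(x,t)>\ell_{k+1}\}\big|.
\end{gather*}
In this proof, $X\lesssim X'$ means that $X\le(2^{k+1}H/d)^mX'$ for some $m$ depending only on $n,p,q,K,r$. Since $2^{k+1}H/d\ge2$, this notation also absorbs constants.

\medskip\noindent\emph{Step 1: the divergence of the truncated flux.}
Let
\[
\phi_k(s)=\min\Big\{1,\frac{(s-\ell_k)_+}{\ell_{k+1}-\ell_k}\Big\},\qquad V_k=\phi_k(E)\,\sigma.
\]
Choose a cut-off function $\eta_k$ that equals $1$ on $Q^{k+1}$, vanishes near the parabolic boundary of $Q^k$, and satisfies $|D\eta_k|^2+|D^2\eta_k|+|\partial_t\eta_k|\le C4^kd^{-2}$. We apply Proposition \ref{prop:cacc} with these choices.

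In $Q^k$, the functions $\psi$ and $\Phi(E)$ vanish outside $S_k$. On $S_k$ we have $\psi\le C2^k$ and $\Phi(E)\le\Lambda\le\Lambda^{2-2\theta}$. Moreover, $\Phi(E)\ge2^{-k-4}\Lambda$ where $E>\ell_{k+1}$. Hence \eqref{key}, \eqref{cacc} and \eqref{sizes} give
\begin{equation}\label{step1}
\Lambda\,a_k+\int_{Q^k}\eta_k^2(\dv V_k)^2\,dz\lesssim W_k.
\end{equation}

\medskip\noindent\emph{Step 2: a comparison function with smaller energy density.}
Suppose that $a_k>0$, and put
\[
\omega_k=\min\{1,\Lambda^{1/p}a_k^{1/n}\}.
\]
We claim that for every $t\in I^{k+1}$ there is $w\in C^1(B^{k+2})$ with
\begin{equation}\label{step2}
F(Dw)\le\ell_{k+2},\qquad|v(\cdot,t)-w|\lesssim\omega_k\qquad\text{in }B^{k+2}.
\end{equation}
Define $h>0$ by $|B_h|=2^{k+4}a_k$.

If $h\le\rho_{k+1}-\rho_{k+2}$, let $w(x)$ be the mean value of $v(\cdot,t)$ over $B_h(x)$. By Jensen's inequality,
\[
F(Dw(x))\le\frac1{|B_h|}\int_{B_h(x)}E(y,t)\,dy\le\ell_{k+1}+\frac{\Lambda a_k}{|B_h|}=\ell_{k+2}.
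\]
By \eqref{sizes}, we also have $|v(\cdot,t)-w|\le\min\{2H,C\Lambda^{1/p}h\}\lesssim\omega_k$.

If instead $h>\rho_{k+1}-\rho_{k+2}=2^{-k-2}d$, then $1\lesssim\omega_k$. In this case $w=0$ satisfies \eqref{step2}, because $F(0)\le K\le\ell_{k+2}$.

\medskip\noindent\emph{Step 3: pairing the flux with $D(v-w)$.}
Write $\eta=\eta_{k+3}$ and $V=V_{k+3}$. Fix $t\in I^{k+3}$ and take $w$ as in Step 2. Where $\phi_{k+3}(E)>0$, convexity gives
\[
\langle\sigma,Dv-Dw\rangle\ge F(Dv)-F(Dw)\ge\ell_{k+3}-\ell_{k+2}=2^{-k-5}\Lambda.
\]
Therefore, at time $t$,
\begin{align*}
2^{-k-5}\Lambda\int_{B^{k+3}}\eta^2\phi_{k+3}(E)\,dx&\le\int_{B^{k+3}}\eta^2\langle V,Dv-Dw\rangle\,dx\\
&=-\int_{B^{k+3}}(v-w)\dv(\eta^2V)\,dx\\
&\lesssim\omega_k\int_{B^{k+3}}\big(\eta^2|\dv V|+|V|\big)\,dx.
\end{align*}
We integrate in $t$. The last integrand vanishes almost everywhere outside $S_{k+3}\subset S_k$. By the Cauchy--Schwarz inequality, \eqref{sizes}, and \eqref{step1} with index $k+3$, we get
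\begin{equation}\label{step3}
Y_{k+4}\lesssim\Lambda^{-1}\,\omega_k\,(Y_kW_k)^{1/2}.
\end{equation}
If $a_k=0$, then $Y_{k+4}=0$, so \eqref{step3} holds in that case too, with $\omega_k=0$.

\medskip\noindent\emph{Step 4: the iteration.}
By H\"older's inequality,
\[
W_k\le\Lambda^{2-2\theta}Y_k+H^2Y_k^{1-2/r}.
\]
We distinguish two cases, according to which term on the right is larger.

Suppose that the first term is larger. Then \eqref{step1} gives $a_k\lesssim\Lambda Y_k$, and hence
\[
\omega_k\le\big(\Lambda^{1/p}a_k^{1/n}\big)^{\theta/4}\lesssim\big(\Lambda^2Y_k^{1/n}\big)^{\theta/4}.
\]
From \eqref{step3} we obtain
\[
Y_{k+4}\lesssim\Lambda^{-\theta/2}\,Y_k^{1+\frac\theta{4n}}.
\]

Suppose that the second term is larger. Then $a_k\lesssim W_k\lesssim Y_k^{1-2/r}$. Using $\omega_k\le\Lambda^{1/p}a_k^{1/n}$ in \eqref{step3}, we obtain
\[
Y_{k+4}\lesssim\Lambda^{-1/p'}\,Y_k^{1+\frac{r-n-2}{nr}}.
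\]
If $v$ is independent of $t$, we have the better bound $a_k\le Y_k/|I^k|\le Y_k/d^2$. This leads to
\[
Y_{k+4}\lesssim\Lambda^{-1/p'}\,Y_k^{1+\frac{r-n}{nr}}.
\]

Since $Y_k\le|Q_1|$, in all cases there is $\beta=\beta(n,p,q,r)>0$ such that
\[
Y_{k+4}\le(2^{k+1}H/d)^m\,\Lambda^{-\beta}\,Y_k^{1+\beta}.
\]
We apply Lemma \ref{lem:it1} to $y_j=Y_{4j}$, with $A=(2H/d)^m\Lambda^{-\beta}$ and $B=16^m$. It shows that $Y_{4j}\to0$ provided that $\Lambda\ge C(H/d)^\kappa$, where $\kappa=m/\beta$. In that case $E\le\Lambda/2$ in $Q_\rho$. We have thus proved that
\[
\sup_{Q_\rho}E\le\tfrac12\sup_{Q_{\rho'}}E+CH^\kappa(\rho'-\rho)^{-\kappa},
\]
and Lemma \ref{lem:it2} completes the proof.
\end{proof}

The last estimate of this section does not use \eqref{rankone}.

\begin{prop}[Uniform higher integrability]\label{prop:int}
Suppose that $|v|\le H$ and $|g|\le H$ in $Q_R$, with $H\ge1$. Then, for every $1\le s<\infty$,
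\[
\int_{Q_{R/4}}|Dv|^s\,dz\le C(n,p,q,K,R,H,s).
\]
\end{prop}

\begin{proof}
\emph{Step 1: an envelope of translates.}
For $\ell>0$ consider the compact convex set $\mathcal K_\ell=\{F\le\ell\}$ and its support function
\[
h_\ell(y)=\max_{\xi\in\mathcal K_\ell}\langle\xi,y\rangle.
\]
By \eqref{growth}, if $\ell$ is large in terms of $q,K,R,H$, then $h_\ell(y)\ge8H|y|/R$. We fix such an $\ell$ and define
\[
U(x,t)=\max_{|y|\le R/2}\big\{v(x+y,t)-h_\ell(y)\big\},\qquad(x,t)\in Q_{R/2}.
\]
The function $U$ is Lipschitz continuous and $v\le U\le H$. Every maximum point $y$ satisfies $|y|\le R/4$.

Since such a point $y$ is interior, $Dv(x+y,t)\in\partial h_\ell(y)$. If $U$ is differentiable at $(x,t)$, then also $DU(x,t)=Dv(x+y,t)$. Now $\partial h_\ell(0)=\mathcal K_\ell$, while for $y\ne0$ the set $\partial h_\ell(y)$ lies in the boundary of $\mathcal K_\ell$. Setting $N=\{U>v\}$, we conclude that
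\begin{equation}\label{levels}
F(DU)=\ell\quad\text{a.e.\ in }N,\qquad E\le\ell\quad\text{in }Q_{R/2}\setminus N.
\end{equation}

We claim that, in the weak sense,
\begin{equation}\label{sub}
\partial_tU-\dv\nabla F(DU)\le H\qquad\text{in }Q_{R/2}.
\end{equation}
Each function $v(\cdot+y,\cdot)-h_\ell(y)$ satisfies this inequality. So does the maximum of two Lipschitz subsolutions $w_1,w_2$. To see this, let $\varphi\ge0$ be a test function and $\gamma=\min\{1,j(w_1-w_2)_+\}$. Test the two inequalities with $\gamma\varphi$ and $(1-\gamma)\varphi$ and add them. The term containing $D\gamma$ is non-negative by monotonicity and can be dropped. Then let $j\to\infty$.

Taking a dense sequence of points $y$, we obtain subsolutions $U_j$ that converge uniformly to $U$. They are uniformly Lipschitz and uniformly semiconvex in $x$, because $v$ is smooth. Hence $DU_j\to DU$ boundedly almost everywhere, and \eqref{sub} follows.

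\medskip\noindent\emph{Step 2: an inequality between levels.}
Let $\eta$ be a cut-off function that equals $1$ on $Q_{R/4}$ and vanishes near the parabolic boundary of $Q_{R/2}$. Fix an integer $m\ge2/\theta$. We subtract the equation for $v$ from \eqref{sub} and test with $\eta^m(U-v)$. Put $X=E+\ell$. Using $0\le U-v\le2H$, \eqref{levels} and Lemma \ref{lem:alg}(i), we get
\begin{equation}\label{test}
\int_N\eta^m\langle\nabla F(DU)-\nabla F(Dv),DU-Dv\rangle\,dz\le C\int_N\eta^{m-1}X^{1-\theta}\,dz,
\end{equation}
where $C$ does not depend on $\ell$.

Let $b$ be as in Lemma \ref{lem:alg}, assume $\ell\ge2b$, and set
\[
S=N\cap\{\ell/(2b)\le E\le2b\ell\}.
\]
The scalar product in \eqref{test} is non-negative everywhere. On $N\setminus S$ it is at least $X/4$, by \eqref{levels} and Lemma \ref{lem:alg}(ii), applied to the pair $(Dv,DU)$ in one order or the other.

Distinguishing the cases $\eta\ge X^{-\theta/2}$ and $\eta<X^{-\theta/2}$, we also have
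\[
\eta^{m-1}X^{1-\theta}\le\ell^{-\theta/2}\eta^mX+\ell^{1-m\theta/2}.
\]
We insert this into \eqref{test}. For large $\ell$, the contribution of $\ell^{-\theta/2}\eta^mX$ on $N\setminus S$ can be absorbed. We are left with
\[
\int_{N\setminus S}\eta^mX\,dz\le C\ell^{1-\theta/2}\int_S\eta^m\,dz+C\ell^{1-m\theta/2}.
\]
Let $\mu(\ell)=\int_{Q_{R/2}\cap\{E>\ell\}}\eta^m\,dz$. By \eqref{levels}, the set $Q_{R/2}\cap\{E>2b\ell\}$ is contained in $N\setminus S$. Hence, for all large $\ell$,
\[
\mu(2b\ell)\le C\ell^{-\theta/2}\mu\big(\ell/(3b)\big)+C\ell^{-m\theta/2}.
\]
The function $\mu$ is bounded by $|Q_R|$. By induction on $j=0,\dots,m$, it follows that $\mu(\ell)\le C\ell^{-j\theta/2}$ for $\ell\ge1$. Choosing $m>2s/\theta$, we obtain a bound for $E$ in $L^s(Q_{R/4})$. The conclusion follows from \eqref{growth}.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:proofs}

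\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $r<\infty$. By Lemma \ref{lem:class}, the results of Section \ref{sec:reg} apply. Let $z_1\in Q_{R/2}(z_0)$, and choose a cylinder $Q$ with
\[
Q_{R/4}(z_1)\Subset Q\Subset Q_R(z_0).
\]
Let $v_j$ and $g_j$ be given by Proposition \ref{prop:approx}. They are smooth on the closure of $Q_{R/4}(z_1)$. By Lemma \ref{lem:Feps}, the integrands $F_{\eps_j}$ belong to one class $\mathcal C(p,q,K)$ and satisfy \eqref{rankone}. Proposition \ref{prop:lip} and \eqref{growth} therefore give
\[
\sup_{Q_{R/8}(z_1)}|Dv_j|\le C\left(\frac{1+\|u\|_{L^\infty(Q_R(z_0))}+\|f\|_{L^r(Q_R(z_0))}}{R}\right)^\kappa,
\]
with $C$ and $\kappa$ independent of $j$. Since $v_j\to u$ in $L^2(Q)$, the same bound holds for $Du$ almost everywhere in $Q_{R/8}(z_1)$. These cylinders cover $Q_{R/2}(z_0)$, which proves \eqref{main}.

If $u$ is stationary, then so are the $v_j$, and Proposition \ref{prop:lip} applies for every $r>n$.
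\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the same approximation with $r=\infty$, so that $v_j$ and $g_j$ are uniformly bounded. By Proposition \ref{prop:int}, the sequence $Dv_j$ is bounded in $L^s(Q_{R/16}(z_1))$ for every $s<\infty$. Hence $Du\in L^s(Q_{R/16}(z_1))$, and a covering argument concludes the proof.
\end{proof}

\section{The time derivative: proof of Theorem \ref{thm3}}\label{sec:time}

\begin{proof}[Proof of Theorem \ref{thm3}]
We first check that $\nabla F$ satisfies \eqref{Vcond}. Let $|\xi|,|\zeta|\le\rho$ and $\omega=\nabla F(\xi)-\nabla F(\zeta)$. Choose $s=s(\rho)>0$ so small that $s|\omega|\le1$ and that $1/s$ exceeds the Lipschitz constant of $\nabla F$ on $B_{\rho+1}$. The convex function $F-\langle\nabla F(\zeta),\cdot\,\rangle$ attains its minimum at $\zeta$ and has gradient $\omega$ at $\xi$. Comparing its values at $\zeta$ and at $\xi-s\omega$, we find
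\begin{equation}\label{coco}
\tfrac s2|\omega|^2\le F(\xi)-F(\zeta)-\langle\nabla F(\zeta),\xi-\zeta\rangle\le\langle\omega,\xi-\zeta\rangle.
\end{equation}

Now let $\eta\in C_0^\infty(\Omega_T)$ with $0\le\eta\le1$. Put $\sigma=\nabla F(Du)$, and write $\tau_hw(x,t)=w(x+h,t)-w(x,t)$ for small $h\in\R^n$. By Theorem \ref{thm1}, $Du$ is bounded near the support of $\eta$. In particular $|\tau_hu|\le C|h|$ there.

We test the equation for $\tau_hu$ with $\eta^2\tau_hu$, which is justified by mollification in time. This gives
\begin{align*}
\int_{\Omega_T}\eta^2\langle\tau_h\sigma,\tau_hDu\rangle\,dz
&=\int_{\Omega_T}\big[\eta\,\partial_t\eta\,|\tau_hu|^2-2\eta\,\tau_hu\,\langle\tau_h\sigma,D\eta\rangle+\eta^2\tau_hf\,\tau_hu\big]\,dz\\
&\le C|h|^2+C|h|\left(\int_{\Omega_T}\eta^2|\tau_h\sigma|^2\,dz\right)^{1/2},
\end{align*}
where we have used that $Df\in L^1_{loc}$. By \eqref{coco} and Young's inequality, the left-hand side is at most $C|h|^2$. Then \eqref{Vcond} yields
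\[
\int_{\Omega_T}\eta^2|\tau_h\mathcal V(Du)|^2\,dz\le C|h|^2.
\]
The function $\mathcal V(Du)$ is locally bounded, again by \eqref{Vcond}. It therefore belongs to $L^2_{loc}(0,T;W^{1,2}_{loc}(\Omega,\R^m))$.

Taking $\mathcal V=\nabla F$, we see that $\dv\sigma\in L^2_{loc}(\Omega_T)$. Hence $\partial_tu=\dv\sigma+f\in L^2_{loc}(\Omega_T)$.
\end{proof}

\end{document}
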